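# Normalizations of Borel orbit closures in spherical varieties have rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borel orbit closures in spherical varieties need not be normal or Cohen–Macaulay. We prove that in characteristic zero their normalizations always have rational singularities. In the projective case, globally generated line bundles of the ambient variety have no higher cohomology on these normalizations, and the character of the space of sections is a multiplicity-free sum of Demazure atoms. For a symmetric subgroup $K\subset G$ in any odd characteristic, the normalization of every $K$-orbit closure in $G/B$ is $F$-rational and satisfies the Kempf and Kodaira vanishing theorems. The normalizations form flat families over $\mathbb Z[1/2]$.

## 1. Introduction

Let $G$ be a connected reductive group over an algebraically closed field $k$, with Borel subgroup $B$ and flag variety $\mathcal B=G/B$. A *spherical variety* is a normal $G$-variety with a dense $B$-orbit. It has finitely many $B$-orbits. In a homogeneous space $G/H$, their closures correspond to the $H$-orbit closures in $\mathcal B$. The main example is a symmetric subgroup $H=G^\theta$, where $\theta$ is an involution.

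Schubert varieties are normal and Cohen–Macaulay, have rational singularities, and satisfy Demazure's vanishing theorem and character formula [BK]. How much of this holds for general orbit closures?

### Previous results

It cannot hold literally. For example, the symmetric $3\times3$ matrices with $x_{11}=\det=0$ form a non-normal Borel orbit closure. There are non-Cohen–Macaulay orbit closures in symmetric spaces [Pin, §7.2.2], and there need not be a Frobenius splitting compatible with all orbit closures [Br01]. The positive results concern special classes.

* In characteristic zero, $G$-stable subvarieties of spherical varieties are normal with rational singularities; see [Pe].
* Brion [Br01, Br03] proved in characteristic zero that *multiplicity-free* orbit closures containing no $G$-orbit have rational singularities. He also proved that multiplicity-free subvarieties of flag varieties are normal and Cohen–Macaulay in every characteristic, with the usual vanishing theorems. Larson [La] recently showed that they are $F$-rational.
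* Particular families are treated by He–Thomsen [HT07, HT12], Achinger–Perrin [AP] and Bender–Perrin [BeP].
* For quasi-split symmetric pairs, Bao and Song [BS22] used quantum symmetric pairs to obtain splittings and vanishing theorems for certain orbit closures, including some divisors that are not multiplicity-free. They constructed models of orbit closures over an open subset of $\operatorname{Spec}\mathbb Z[1/2]$, and expected that no odd prime has to be removed [BS22, §1.3.6]. Their recent paper [BS26] proves $F$-regularity for a different stratification, by double Bruhat cells.

We show that after normalization no restriction on the orbit closure is needed.

### New results

Let $X$ be spherical. A *$B$-cover* is a normal irreducible $B$-variety $Y$ with a finite equivariant morphism $\nu:Y\to X$, not necessarily surjective. The normalization of any $B$-orbit closure is an example. For a simple reflection $s$ with minimal parabolic subgroup $P_s$, let $s*Y$ be the Stein factorization of $P_s\times^BY\to X$. It is again a $B$-cover.

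Let $Q(\mu)$ be van der Kallen's minimal relative Schubert module, recalled in §2. Its character is a Demazure atom, up to duality. We omit pullbacks of line bundles from the notation.

**Theorem A.** *Suppose $\operatorname{char}k=0$. Let $X$ be a spherical variety and $Y$ the normalization of a $B$-orbit closure in $X$, or any $B$-cover.*

1. *$Y$ has rational singularities. In particular it is Cohen–Macaulay.*
2. *If $X$ is projective and $L$ is a globally generated line bundle on $X$, then $H^i(Y,L)=0$ for $i>0$.*
3. *If moreover $L$ is $G$-linearized, then $H^0(Y,L)$ has a filtration whose quotients are pairwise distinct modules $Q(\mu)$. For $\lambda$ dominant and $w=s_1\cdots s_n$ reduced, $Q(w\lambda)$ occurs if and only if $H^0(s_n*\cdots*s_1*Y,L)$ contains a $B$-eigenvector of weight $\lambda$.*

A $B$-orbit closure $Y$ is *multiplicity-free* if, whenever $P_sY\ne Y$, the map $P_s\times^BY\to P_sY$ is birational and $P_sY$ is multiplicity-free.

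**Theorem B.** *In characteristic zero, every multiplicity-free $B$-orbit closure in a spherical variety is normal and has rational singularities.*

This was stated in [Br01, Theorem 5]. Zwara found an error in the proof for orbit closures that contain a $G$-orbit, and the statement was restricted accordingly [Br03, §3, Remark 3]. The version in [GKLX, Lemma A.1] still has an extra hypothesis. Theorem B restores the original statement.

In any characteristic, let $\pi_s:\mathcal B\to\mathcal B_s=G/P_s$ be the projection. Let $H\subset G$ be a closed connected subgroup with finitely many orbits on $\mathcal B$. Call $H$ *tame* if, for every orbit closure $V$ and every $s$ such that $V\to\pi_s(V)$ is generically finite, the degree of this map is invertible in $k$. This is automatic in characteristic zero. It holds for $(G^\theta)^\circ$ in every characteristic other than $2$ (Lemma 5.1).

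**Theorem C.** *Let $H$ be tame and let $Y$ be the normalization of any $H$-orbit closure in $\mathcal B$.*

1. *$Y$ is Cohen–Macaulay. It is $F$-rational in positive characteristic and has rational singularities in characteristic zero.*
2. *If $L$ is a globally generated line bundle on $\mathcal B$, then $H^i(Y,L)=0$ for $i>0$.*
3. *If $L$ is an ample line bundle on $\mathcal B$, then $H^i(Y,L^{-1})=0$ for $i<\dim Y$.*

Parts (1) and (2) follow for partial flag varieties by pulling back to $\mathcal B$.

Finally, let $\mathbf G$ be a split reductive group over $\mathbb Z[1/2]$ with an involution $\theta$. Let $\mathbf K$ be the identity component of $\mathbf G^\theta$, or the symmetric subgroup scheme $\mathbf G^\imath$ of [BS22]. Let $x$ be a $\mathbb Z[1/2]$-point of the flag scheme whose Borel subgroup contains a $\theta$-stable maximal torus. The orbit representatives of [BS22, §2.4.3] have this property. Let $\mathcal Z$ be the scheme-theoretic image of the orbit map $g\mapsto gx$ on $\mathbf K$.

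**Theorem D.** *The normalization of $\mathcal Z$ is flat and projective over $\mathbb Z[1/2]$. Its fibre over any algebraically closed field $k$ of characteristic $\neq2$ is the normalization of $\overline{\mathbf K_kx_k}$. If this orbit closure is normal for some $k$ of odd characteristic, then it equals $\mathcal Z_k$, and the corresponding orbit closure in characteristic zero is normal.*

So the expectation of Bao and Song holds after normalization. We do not decide whether the fibres of $\mathcal Z$ itself are always reduced, or whether the normalizations are Frobenius split.

### Method

Finite covers are essential, because the class of normalized orbit closures is not closed under $Y\mapsto s*Y$. For Theorem A we test cohomology against van der Kallen's filtration of $k[B]$. Each test reduces to the $G$-invariant cohomology of a variety with a dense orbit, which vanishes by Teleman's work on quantization.

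Theorem C uses the descending induction of Seshadri and Brion [Br03], which Larson [La] applied to test modules. The new ingredient there is Lemma 5.3, which makes the induction work for covers.

## 2. Notation and quoted results

The roots of $B$ are positive. For a rational $B$-module $N$, let $\mathcal L(N)$ be the associated sheaf on $\mathcal B$, and put $D_sN=H^0(P_s/B,\mathcal L(N))$. Put $L_\lambda=\mathcal L(k_{-\lambda})$. It is globally generated exactly when $\lambda$ is dominant.

When using weights, we replace $G$ by a finite central cover that is the product of a torus and a simply connected group. Then every line bundle on a normal $G$-variety can be linearized.

Write $X_w$ and $X^w$ for the Schubert and opposite Schubert varieties, $\partial$ for their boundaries, and $\mathcal O(-\partial)$ for the ideal sheaf of the boundary.

**(F1) Schubert varieties** [BK, Chapters 2–3; Ja, II.14]. Scheme-theoretic intersections of unions of Schubert varieties are reduced. For dominant $\lambda$ and $i>0$, we have $H^i(X^w,L_\lambda(-\partial))=0$. Moreover,
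$$R\Gamma\big(P_s/B,\mathcal L(H^0(X_w,L_\lambda))\big)=H^0(X_{sw},L_\lambda)\quad\text{if }sw>w,$$
$$\pi_s^*R\pi_{s*}\mathcal O_{X_w}=\mathcal O_{X_{ws}}\quad\text{if }ws>w.$$

**(F2) Van der Kallen's theorems** [vdK89; vdK93, Chapters 2–3; see also BP, §4]. For dominant $\lambda$ put
$$P(-w\lambda)=H^0(X_w,L_\lambda),\qquad Q(-w\lambda)=H^0(X_w,L_\lambda(-\partial)).$$
The first module depends only on $w\lambda$. In the second, $w$ is chosen of minimal length for the given $w\lambda$. Then:

* $k[B]$ has an exhaustive increasing filtration with quotients of the form $P(\mu)$.
* A finite-dimensional $B$-module $M$ has a filtration with quotients of the form $Q(\mu)$ if and only if $H^i(B,M\otimes P(\mu))=0$ for all $\mu$ and all $i>0$. The multiplicity of $Q(\mu)$ is then $\dim(M\otimes P(-\mu))^B$.

**(F3) Kollár's theorem** [Ko, Theorem 7.1]. Let $h:Z\to Z'$ be a surjective morphism of smooth complex projective varieties. If its general fibre $F$ is connected and $H^i(F,\mathcal O_F)=0$ for $i>0$, then $Rh_*\mathcal O_Z=\mathcal O_{Z'}$.

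**(F4)** If a linear algebraic group acts on $\mathbb P^1$ with finitely many orbits, the complement of its dense orbit has at most two points. Indeed, the identity component acts nontrivially and fixes this complement pointwise.

## 3. Proof of Theorem A

In §§3–4 we may assume $k=\mathbb C$, by the Lefschetz principle. Since $X$ has finitely many $B$-orbits, every $B$-cover has a dense $B$-orbit. Consequently, in the sections of a $B$-linearized line bundle on a $B$-cover, the eigenvectors of a given weight span a space of dimension at most one.

**Lemma 3.1.** *Let $\Omega$ be a smooth projective $G$-variety with a dense orbit, and $\mathcal M$ a globally generated $G$-linearized line bundle. Then $H^i(\Omega,\mathcal M)^G=0$ for $i>0$.*

*Proof.* Take the Kirwan–Ness stratification for $\mathcal M+\varepsilon\mathcal A$, where $\mathcal A$ is ample and linearized and $\varepsilon>0$ is small and rational. We recall its properties from [Te, §1].

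Each unstable stratum has the form $G\times^PA$. Here $P$ is a parabolic subgroup with Levi factor $P_0$ and nilpotent radical $\mathfrak n$, attached to a one-parameter subgroup $\mathbb T$ central in $P_0$. The variety $A$ is a bundle of affine spaces over a $\mathbb T$-fixed variety $C$, equivariantly for $P\to P_0$. The variety $C$ has a good quotient by $P_0$. Signs are chosen so that $\mathbb T$ has positive weights on $\mathfrak n^*$ and on the fibre coordinates of $A\to C$.

By [Te, Lemma 1.2], applied to the morphism defined by $\mathcal M$, the weight of $\mathbb T$ on $\mathcal M|_C$ is nonnegative. It follows that the $G$-invariant cohomology of $\mathcal M$ with supports in any non-open stratum vanishes [Te, proof of Proposition 2.6 and Remark 2.12(i)]. Hence
$$H^i(\Omega,\mathcal M)^G=H^i(S,\mathcal M)^G,$$
where $S$ is the open stratum.

If $S$ is the semistable locus, its good quotient is a point, because it has a dense orbit. So $S$ is affine and we are done.

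Otherwise $S=G\times^PA$. Then $P_0$ has a dense orbit in $C$, so $C$ is affine for the same reason, and so is $A$. Put $M=H^0(A,\mathcal M)$. We obtain
$$H^i(S,\mathcal M)^G=H^i(P,M)=H^i(\mathfrak n,M)^{P_0}.$$
The $\mathbb T$-weights of $M$ are nonnegative. For $i>0$, those of $\Lambda^i\mathfrak n^*\otimes M$ are therefore positive, and the last group is zero. ∎

Suppose for now that $X$ is projective, and fix a globally generated $G$-linearized line bundle $L$. Let $Z$ be a smooth projective $B$-variety with an equivariant map $f:Z\to X$. The variety $G\times^BZ$ has maps $q$ to $\mathcal B$ and $a$ to $X$, given by $q[g,z]=gB$ and $a[g,z]=gf(z)$. For a rational $B$-module $N$, define
$$E^i(Z,N)=H^i\big(G\times^BZ,\ a^*L\otimes q^*\mathcal L(N)\big)^G.$$
These groups have the following properties.

**(a)** They form a cohomological $\delta$-functor in $N$ that commutes with direct limits, since $G$ is linearly reductive.

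**(b)** $E^i(Z,k[B])=H^i(Z,L)$. Indeed, $\mathcal L(k[B])$ is the direct image of $\mathcal O_G$. So the left side is $H^i(G\times Z,\mathcal O_G\boxtimes L)^G$.

**(c)** If $h:Z\to Z'$ is equivariant over $X$ and $Rh_*\mathcal O_Z=\mathcal O_{Z'}$, then $E^i(Z,N)=E^i(Z',N)$.

**(d)** If $H^1(P_s/B,\mathcal L(N))=0$, then $E^i(P_s\times^BZ,N)=E^i(Z,D_sN)$. Indeed, the map
$$G\times^BP_s\times^BZ\to G\times^BZ,\qquad[g,p,z]\mapsto[gp,z],$$
is the base change of $\pi_s$ along $\pi_sq$. So the derived direct image of the pullback of $\mathcal L(N)$ is $q^*\mathcal L(D_sN)$.

All resolutions below are projective and $B$-equivariant.

**Lemma 3.2.** *Let $Z$ be a resolution of a $B$-cover $Y$, and $Z'$ a resolution of $s*Y$. Then $E^i(P_s\times^BZ,N)\cong E^i(Z',N)$.*

*Proof.* Let $Z''$ resolve the closure of the graph of $P_s\times^BZ\dashrightarrow Z'$. Property (c) applies to the birational map $Z''\to P_s\times^BZ$.

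A general fibre $F$ of $Z''\to Z'$ is smooth, and it is connected by the definition of the Stein factorization. Both $P_s\times^BZ$ and $s*Y$ have dense $P_s$-orbits. Thus $F$ is birational to a fibre of an equivariant map between two $P_s$-orbits. Such a fibre is homogeneous under a linear algebraic group, so $F$ is unirational. Hence $H^i(F,\mathcal O_F)=0$ for $i>0$. By (F3), property (c) also applies to $Z''\to Z'$. ∎

*Proof of Theorem A.* We claim that for every resolution $Z$ of every $B$-cover $Y$,
$$E^i\big(Z,H^0(X_w,L_\lambda)\big)=0\qquad(i>0,\ \lambda\text{ dominant}).\tag{3.1}$$
For $w=e$, this is Lemma 3.1 for $\Omega=G\times^BZ$ and $\mathcal M=a^*L\otimes q^*L_\lambda$. If $sw>w$, then (F1), (d) and Lemma 3.2 give
$$E^i\big(Z,H^0(X_{sw},L_\lambda)\big)\cong E^i\big(Z',H^0(X_w,L_\lambda)\big),$$
where $Z'$ resolves $s*Y$. So (3.1) follows by induction on the length of $w$.

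By (F2) and (a), $E^i(Z,k[B])=0$ for $i>0$. By (b),
$$H^i(Z,L)=0\qquad(i>0).\tag{3.2}$$
Applying this to high powers of an ample line bundle gives $R^if_*\mathcal O_Z=0$ for $i>0$. Since $Y$ is normal and finite over $X$, it has rational singularities. Now (3.2) gives (2).

If $X$ is not projective, Sumihiro's theorem covers it by $G$-stable open sets, each of which is open in a projective spherical variety. A $B$-cover over such an open set extends to the projective variety: normalize the closure of its image in its function field. This proves (1) in general.

For (3), put $M=H^0(Y,L)$. By (3.2),
$$E^i(Z,N)=H^i(\mathcal B,\mathcal L(M\otimes N))^G=H^i(B,M\otimes N).$$
So (3.1) and (F2) give the filtration. To find the multiplicities, note that $H^0(s*Y,L)=D_sM$. Frobenius reciprocity and the tensor identity give
$$(M\otimes D_sN)^B=(D_sM\otimes D_sN)^{P_s}=(D_sM\otimes N)^B.$$
Iterating along a reduced word $w=s_1\cdots s_n$, we obtain an isomorphism, natural in $Y$,
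$$\big(H^0(Y,L)\otimes P(-w\lambda)\big)^B\cong\big(H^0(s_n*\cdots*s_1*Y,L)\otimes k_{-\lambda}\big)^B.\tag{3.3}$$
The right side is the space of eigenvectors of weight $\lambda$, which has dimension at most one. ∎

## 4. Proof of Theorem B

Let $Y\subset X$ be multiplicity-free, with normalization $Y^\nu$. The subvariety $GY$ is normal and spherical [Pe], so we may assume $X=GY$. Multiplicity-freeness then depends only on the open $G$-orbit. As in §3, we may therefore assume that $X$ is projective. Let $L$ be globally generated and $G$-linearized.

**Lemma 4.1.** *Every $B$-eigenvector $\sigma\in H^0(Y^\nu,L)$ of dominant weight $\lambda$ is the pullback of a $B$-eigenvector in $H^0(X,L)$.*

*Proof.* Put $\mathcal M=L_\lambda\boxtimes L$ on $\mathcal B\times X=G\times^BX$. We regard $\sigma$ as a $G$-invariant section of $\mathcal M$ on $G\times^BY^\nu$. This variety is finite over $\mathcal B\times X$, and $\mathcal M$ is globally generated. So $\sigma$ is integral over $\bigoplus_mH^0(\mathcal B\times X,\mathcal M^m)$.

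Apply the Reynolds operator to a homogeneous integral equation for $\sigma$. Some invariant coefficient of positive degree $m$ must have nonzero pullback. After scaling, it gives a $B$-eigenvector $\phi\in H^0(X,L^m)$ of weight $m\lambda$ whose pullback to $Y^\nu$ is $\sigma^m$.

Suppose $Y_1=P_sY\neq Y$. We show that on $Y_1^\nu$, too, $\phi$ is the $m$-th power of an eigenvector of weight $\lambda$. Choose $y$ in the dense $B$-orbit of $Y$, and let $\Gamma$ be its stabilizer in $P_s$. Since $P_s\times^BY\to Y_1$ is birational, $\Gamma\subset B$.

The invariant section of $\mathcal M^m$ given by $\phi$ restricts to a $\Gamma$-invariant section $\phi_y$ on $P_s/B\times\{y\}\cong\mathbb P^1$. Its value at the $\Gamma$-fixed point $eB$ is $\sigma(y)^m\ne0$. The group $\Gamma$ has finitely many orbits on $P_s/B$, because $B$ has finitely many orbits on $P_sy$. By (F4), $\phi_y$ vanishes at no more than one point.

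Hence $\phi_y=h^m$ for a unique section $h$ of $\mathcal M$ on this line with $h(eB)=\sigma(y)$. By uniqueness, $h$ is $\Gamma$-invariant. It therefore extends to a $P_s$-invariant section on $P_s/B\times P_sy$. Restricting to $\{eB\}\times P_sy$ gives an eigenvector $\sigma_1$ of weight $\lambda$ with $\sigma_1^m=\phi$. By normality, $\sigma_1$ is regular on $Y_1^\nu$.

Repeating this until we reach $X$, we find an eigenvector $\sigma_X\in H^0(X,L)$ of weight $\lambda$ with $\sigma_X^m=\phi$. Its pullback to $Y^\nu$ is nonzero, hence proportional to $\sigma$. ∎

For multiplicity-free $Y$ we have $s*Y^\nu=(P_sY)^\nu$ for every $s$. Also $s*X=X$. So (3.3) and Lemma 4.1 show that
$$\big(H^0(X,L)\otimes N\big)^B\longrightarrow\big(H^0(Y^\nu,L)\otimes N\big)^B$$
is surjective for every $N=P(\mu)$. By (3.1), both sides are exact on short exact sequences of modules filtered by the $P(\mu)$. Hence the map is surjective for $N=k[B]$. That is, $H^0(X,L)\to H^0(Y^\nu,L)$ is surjective.

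Taking $L$ sufficiently ample shows that $\mathcal O_X\to\nu_*\mathcal O_{Y^\nu}$ is surjective. So $Y=Y^\nu$, and Theorem A applies. ∎

## 5. Proof of Theorem C

Let $p\ge0$ be the characteristic of $k$. Each $\pi_s$ is a projective line bundle, and $\mathcal O(1):=L_\rho$ has degree one on its fibres. Call a closed subset of $\mathcal B$ *$s$-stable* if it is a union of fibres of $\pi_s$. A proper closed subset that is $s$-stable for every $s$ is empty.

We say that $s$ *raises* an irreducible closed set $V$ if $V$ is not $s$-stable. Equivalently, $V\to\pi_s(V)$ is generically finite. The stabilizer in $H$ of a point of $\mathcal B_s$ has finitely many orbits on the fibre, so (F4) applies to it.

**Lemma 5.1.** *If $p\ne2$, then $K=(G^\theta)^\circ$ is tame, and the degrees in the definition are $1$ or $2$.*

*Proof.* There are finitely many orbits by [Sp]. For a parabolic subgroup $P$, the scheme $P\cap\theta P$ is smooth, since $P$ and $\theta P$ share a maximal torus. Its fixed scheme $G^\theta\cap P$ is smooth because $p\neq2$. So the orbit maps of $K$ on $\mathcal B_s$ are separable, and hence so is $V\to\pi_s(V)$. Its degree is at most $2$ by (F4). ∎

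The next lemma is a form of Brion's [Br01, Lemma 8].

**Lemma 5.2.** *If $E$ is a coherent sheaf on $\mathcal B$ with $\pi_{s*}E=0$, then $\operatorname{Supp}E$ is $s$-stable.*

*Proof.* Suppose $s$ raises a component $W$ of the support. The subsheaf $E'$ of sections supported on $W$ has support $W$. Since $W\to\pi_s(W)$ is generically finite, $\pi_{s*}E'\neq0$. This contradicts $\pi_{s*}E=0$. ∎

### 5.1. Covers

Let $H$ be tame. An *$H$-cover* of an orbit closure $V$ is a normal irreducible $H$-variety $Y$ with a finite surjective equivariant map $Y\to V$ whose degree is invertible in $k$. We prove Theorem C for all $H$-covers. We identify sheaves on $Y$ with their direct images on $\mathcal B$.

Fix $s$ and write $\pi=\pi_s$. Let $Y\xrightarrow{g}S\to\mathcal B_s$ be the Stein factorization, and put
$$Y^s=S\times_{\mathcal B_s}\mathcal B.$$
This is a $\mathbb P^1$-bundle over the normal variety $S$, and $\mathcal O_{Y^s}=\pi^*\pi_*\mathcal O_Y$.

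The variety $Y^s$ is an $H$-cover of $\pi^{-1}\pi(V)$. Indeed, if $s$ raises $V$, then $g$ is birational and the degree of $Y^s$ is $\deg(Y/V)\deg(V/\pi(V))$. If $V$ is $s$-stable, then $Y\to V$ factors through $Y^s$, so the degree of $Y^s$ divides that of $Y$.

**Lemma 5.3.** *Suppose $V$ is $s$-stable. There is a decomposition of $\mathcal O_{\mathcal B}$-modules*
$$\mathcal O_Y=\mathcal O_{Y^s}\oplus(\pi^*M)(-1)$$
*with $M$ coherent on $\mathcal B_s$. If $p>0$, the $p$-th power map preserves both summands.*

*Proof.* Let $n=\deg(Y/V)$ and let $O=Hx$ be the dense orbit of $V$. The map $Y\to V$ is separable, hence étale over $O$ by equivariance. The stabilizer $H_x$ acts transitively on the $n$ points over $x$.

Since $H_x$ lies in a Borel subgroup, its unipotent elements form a normal subgroup with abelian quotient. This subgroup acts on the fibre through a $p$-group, or trivially if $p=0$. Its orbits all have the same size, which divides $n$. So it acts trivially. Therefore $Y$ restricts over $O$ to a torsor under an abelian group $\Gamma$ of order $n$. On the normalization $V^\nu=Y/\Gamma$ we obtain
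$$\mathcal O_Y=\bigoplus_{\chi\in\widehat\Gamma}A_\chi,$$
where each $A_\chi$ is reflexive of rank one.

Now $V^\nu$ is a projective line bundle over the normalization of $\pi(V)$. By the description of the class group of a projective bundle, $A_\chi\cong(\pi^*M_\chi)(n_\chi)$ for a coherent sheaf $M_\chi$ and an integer $n_\chi$. We claim that $n_\chi\in\{0,-1\}$.

Let $C\cong\mathbb P^1_\kappa$ be the generic fibre of $V\to\pi(V)$, and let $z_i$ be its points outside $O$. Each $z_i$ is the generic point of an orbit closure raised by $s$. By tameness it is separable over $\kappa$. So (F4) gives $\sum\deg z_i\le2$.

Multiplication identifies $A_\chi^{\otimes n}|_C$ with an ideal $\mathcal O_C(-\sum a_iz_i)$, since $Y$ is a torsor over $O$. We have $a_i<n$. Otherwise a local generator of $A_\chi$ divided by a uniformizer at $z_i$ would be integral, contradicting the normality of $Y$. Thus
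$$0\ \ge\ n\,n_\chi=-\sum a_i\deg z_i\ >\ -2n,$$
which proves the claim.

It follows that $\mathcal O_{Y^s}=\pi^*\pi_*\mathcal O_Y$ is the sum of the $A_\chi$ with $n_\chi=0$. This is a subring, so these characters form a subgroup of $\widehat\Gamma$. The $p$-th power map sends $A_\chi$ to $A_{\chi^p}$. As $p\nmid n$, the map $\chi\mapsto\chi^p$ preserves the subgroup and its complement. ∎

**Lemma 5.4.** *Let $g:Y\to S$ be a proper birational morphism of normal varieties with fibres of dimension at most one. If $S$ is $F$-rational, or has rational singularities in characteristic zero, then $Rg_*\mathcal O_Y=\mathcal O_S$.*

*Proof.* Only $R^1g_*\mathcal O_Y$ is in question. Suppose it is nonzero, and localize $S$ at the generic point of a component of its support. Call the local ring $(R,\mathfrak m)$. Its dimension $c$ is at least $2$.

The ring $R$ is Cohen–Macaulay and pseudo-rational; in positive characteristic this is [Sm]. If $c=2$, pseudo-rationality gives $H^1(Y,\mathcal O_Y)=0$ for every normal proper birational model [LT, §2].

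Suppose $c\ge3$, and let $E$ be the closed fibre. Its points have codimension at least $c-1\ge2$ in the normal scheme $Y$, so $H^1_E(Y,\mathcal O_Y)=0$. Since $R^1g_*\mathcal O_Y$ vanishes away from $\mathfrak m$,
$$H^1(Y\setminus E,\mathcal O_Y)=H^2_{\mathfrak m}(R)=0.$$
Again $H^1(Y,\mathcal O_Y)=0$. In both cases we have a contradiction. ∎

### 5.2. Singularities

If $p=0$, the quotient $H\backslash(Y\times_{\mathcal B}G)$ is a $B$-cover over the spherical variety $H\backslash G$. The variety $Y\times_{\mathcal B}G$ is smooth and surjective over both this quotient and $Y$. So Theorem C(1) follows from Theorem A.

Let $p>0$, let $F$ be the Frobenius morphism, and let $T:F_*\omega_Y\to\omega_Y$ be its trace. We use the following facts [BST, §2; Ve].

* There is a smallest nonzero coherent subsheaf $\tau_Y\subset\omega_Y$ with $T(F_*\tau_Y)\subset\tau_Y$, the *test module*. Its formation commutes with restriction to open sets, and $\tau_Y=\omega_Y$ on the smooth locus.
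* $Y$ is $F$-rational at a point exactly when it is Cohen–Macaulay and $\tau_Y=\omega_Y$ there.
* $F$-rationality ascends and descends along smooth surjections.

We argue by descending induction on $d=\dim V$. If $s$ raises $V$, then $Y^s$ is $F$-rational by induction, and hence so is $S$. Lemma 5.4 and Grothendieck duality give
$$Rg_*\omega_Y^\bullet=\omega_S[d].$$
The fibres of $g$ have dimension at most one, so there are exact sequences
$$0\to R^1g_*\mathcal H^{j-1}(\omega_Y^\bullet)\to\mathcal H^j(Rg_*\omega_Y^\bullet)\to g_*\mathcal H^j(\omega_Y^\bullet)\to0.$$
Therefore, when $s$ raises $V$,
$$g_*\omega_Y=\omega_S,\qquad R^1g_*\omega_Y=0,\qquad g_*\mathcal H^j(\omega_Y^\bullet)=0\quad(j>-d).\tag{5.1}$$
If $V=\mathcal B$, no $s$ raises $V$, and the two steps below use no induction hypothesis.

**Step 1: every $H$-cover of $V$ is Cohen–Macaulay.** Fix $j>-d$. On $\mathcal B$ we have
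$$\mathcal H^j(\omega_Y^\bullet)=\mathcal Ext_{\mathcal B}^{\dim\mathcal B+j}(\mathcal O_Y,\omega_{\mathcal B}).$$
Its support is a proper closed subset of $V$.

If $s$ raises $V$, this support is $s$-stable by (5.1) and Lemma 5.2. If $V$ is $s$-stable, Lemma 5.3 writes $\mathcal O_Y$ as a sum of pullbacks from $\mathcal B_s$ twisted by line bundles. Its $\mathcal Ext$ sheaves have the same form, so the support is again $s$-stable. Hence the support is empty.

**Step 2: $\tau_Y=\omega_Y$.** It suffices to show that the support of $\omega_Y/\tau_Y$ in $\mathcal B$ is $s$-stable for each $s$. We work over an affine open set $U\subset\mathcal B_s$ meeting $\pi(V)$.

The singular locus of $Y$ has dimension at most $d-2<\dim\pi(V)$. So there is a function $c\in\mathcal O(U)$, not identically zero on $\pi(V)$, that annihilates $\omega_Y/\tau_Y$. If $V$ is $s$-stable, choose $c$ to annihilate $\omega_{Y^s}/\tau_{Y^s}$ as well. Consider
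$$\Phi:\bigoplus_{e=0}^mF^e_*\omega_Y\longrightarrow\omega_Y,\qquad(\eta_e)\longmapsto\sum_eT^e(c\eta_e).$$
As $m$ grows, the images stabilize to a nonzero $T$-stable subsheaf of $\tau_Y$. So $\operatorname{im}\Phi=\tau_Y$ for large $m$.

*Suppose $s$ raises $V$.* Frobenius direct image commutes with $Rg_*$, and $R^1g_*$ is right exact. By (5.1), $R^1g_*\tau_Y=0$. The subsheaf $g_*\tau_Y\subset g_*\omega_Y=\omega_S$ is nonzero and stable under the trace. It equals $\omega_S$, because $S$ is $F$-rational. Hence $g_*(\omega_Y/\tau_Y)=0$, and Lemma 5.2 applies.

*Suppose $V$ is $s$-stable.* Dualizing Lemma 5.3 gives a decomposition
$$\omega_Y=\omega_{Y^s}\oplus\omega',\qquad\omega'\cong(\pi^*M')(-1),\tag{5.2}$$
which is preserved by $T$ and by $c$. So $\Phi=\Phi_0\oplus\Phi'$.

For large $m$ the cokernel of $\Phi_0$ is $\omega_{Y^s}/\tau_{Y^s}$. By Step 1, its support is the non-$F$-rational locus of $Y^s$. This is a union of fibres of $Y^s\to S$, so its image in $\mathcal B$ is $s$-stable.

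The source and target of $\Phi'$ are both killed by $R\pi_*$. Hence $R^1\pi_*(\operatorname{im}\Phi')=0$, and then $\pi_*(\operatorname{coker}\Phi')=0$. By Lemma 5.2 this cokernel also has $s$-stable support.

This proves Theorem C(1). ∎

### 5.3. Vanishing

Put $\Delta_s=\pi_s^*R\pi_{s*}$. Lemmas 5.3 and 5.4, together with part (1), show that for every $H$-cover $Y$ and every $s$,
$$\Delta_s\mathcal O_Y=\mathcal O_{Y^s}.\tag{5.3}$$

**Lemma 5.5.** *Let $\mathcal C$ be a class of coherent sheaves on $\mathcal B$ such that, for all $E\in\mathcal C$ and all $s$, the complex $\Delta_sE$ is a sheaf in $\mathcal C$. Then $H^i(\mathcal B,E\otimes L_\lambda)=0$ for $E\in\mathcal C$, $\lambda$ dominant and $i>0$.*

*Proof.* The projection formula gives
$$R\Gamma(E\otimes^L\Delta_sE')=R\Gamma(\Delta_sE\otimes^LE').$$
By (F1), it follows that $R\Gamma(E\otimes^L\mathcal O_{X_w})$ is the derived fibre at $eB$ of a sheaf in $\mathcal C$. So it lies in degrees $\le0$.

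The diagonal of $\mathcal B\times\mathcal B$ degenerates flatly, through graphs of elements of $G$, to the reduced union $\Sigma=\bigcup_wX_w\times X^w$; see [BP], or [Br03, Theorem 1 and its proof]. Order the Weyl group linearly, refining the Bruhat order. The component $X_w\times X^w$ meets the union of the later components in $X_w\times\partial X^w$, and this intersection is reduced by (F1). So $\mathcal O_\Sigma$ has a filtration with quotients $\mathcal O_{X_w}\boxtimes\mathcal O_{X^w}(-\partial)$.

By the Künneth formula and (F1), $R\Gamma\big((E\boxtimes L_\lambda)\otimes^L\mathcal O_\Sigma\big)$ lies in degrees $\le0$. By semicontinuity for perfect complexes, so does $R\Gamma(E\otimes\gamma^*L_\lambda)$ for some $\gamma\in G$. Finally, $\gamma^*L_\lambda\cong L_\lambda$. ∎

Theorem C(2) follows from (5.3) and Lemma 5.5.

For (3), let $\mathcal C$ be the class generated under extensions and direct summands by the sheaves $\omega_Y(1)$, where $Y$ runs over all $H$-covers. To apply Lemma 5.5, it suffices to show that $\Delta_s(\omega_Y(1))\in\mathcal C$.

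If $V$ is $s$-stable, then (5.2) gives $\Delta_s(\omega_Y(1))=\omega'(1)$, which is a summand of $\omega_Y(1)$.

Suppose $s$ raises $V$. The diagonal in $\mathcal B\times_{\mathcal B_s}\mathcal B$ has ideal $\mathcal O(-1)\boxtimes\omega_\pi(1)$. This gives a distinguished triangle
$$(\Delta_s\omega_Y)\otimes\omega_\pi(1)\longrightarrow\Delta_s(\omega_Y(1))\longrightarrow\omega_Y(1).$$
By Lemma 5.4 and duality, $Rg_*\omega_Y=\omega_S$. So the first term is $\omega_{Y^s}(1)$, and the middle term lies in $\mathcal C$.

Thus $H^i(Y,\omega_Y\otimes L_{\lambda+\rho})=0$ for $i>0$ and $\lambda$ dominant. Serre duality gives (3). ∎

## 6. Proof of Theorem D

The fixed scheme of an involution on a smooth $\mathbb Z[1/2]$-scheme is smooth [Ed, §3]. So $\mathbf G^\theta$ is smooth. Its identity component is open, closed and reductive [Co, Proposition 3.1.3]. In the setting of [BS22], $\mathbf G^\imath=\mathbf G^\theta$ over $\mathbb Z[1/2]$, since both are flat closed subschemes with the same generic fibre.

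It follows that $\mathcal Z$ is reduced and flat, and that its normalization is flat and projective. The assertion about fibres of characteristic zero is immediate.

Let $k$ be algebraically closed of characteristic $p>2$, and let $R$ be its ring of Witt vectors. The map $\mathbb Z[1/2]\to R$ is flat with geometrically regular fibres. So scheme-theoretic image and normalization commute with this base change, and we work over $R$. Let $\mathbf V$ be the normalization of $\mathcal Z_R$. Until Step 4, $\mathbf K$ is the identity component.

Let $B_x$ be the Borel subgroup of $x$, and $T_x\subset B_x$ a $\theta$-stable maximal torus. It is split over $R$. The stabilizer $\mathbf K_x$ is open in $(B_x\cap\theta B_x)^\theta$, so it is smooth.

**Step 1: a relative Bott–Samelson variety.** We construct a smooth projective $R$-scheme $\mathbf Z$ and a map $f:\mathbf Z\to\mathcal B_R$ with the following property on each geometric fibre: $Rf_*\mathcal O=\mathcal O_Y$, where $Y$ is a $K$-cover of $\overline{Kx}$ whose degree is a power of $2$.

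We use induction on the number $l(x)$ of roots $\alpha>0$ of $(B_x,T_x)$ with $\theta\alpha<0$, following the rank one analysis of [Sp]. If $l(x)=0$, then $B_x$ is $\theta$-stable and $\mathbf K_x$ is a Borel subgroup of $\mathbf K$. Take $\mathbf Z=\mathbf K/\mathbf K_x$.

Otherwise choose a simple root $\alpha$ with $\theta\alpha<0$. Let $s$ be its type and $\ell\cong\mathbb P^1_R$ the fibre of $\pi_s$ through $x$. We find a point $x'\in\ell(R)$ whose Borel subgroup contains a $\theta$-stable maximal torus, with $l(x')<l(x)$.

* If $\theta\alpha\ne-\alpha$, take the other $T_x$-fixed point. Then $l(x')=l(x)-2$.
* If $\theta\alpha=-\alpha$, then $\theta$ preserves the Levi subgroup with roots $\pm\alpha$. It acts on the flag scheme $\ell$ of this subgroup, exchanging the two $T_x$-fixed points. Its fixed scheme is finite étale of degree two, so it consists of two disjoint sections $x',x''$. Their common stabilizer in the Levi subgroup is a $\theta$-stable maximal torus, and $l(x')=l(x)-1$.

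On each geometric fibre, the stabilizer of $\pi_s(x)$ in $K$ is smooth. Its Lie algebra contains $e_{-\alpha}+\theta e_{-\alpha}$, which has nonzero image in the tangent space of $\ell$ at $x$. Hence $Kx\cap\ell$ is dense in $\ell$, and
$$\overline{Kx}=\pi_s^{-1}\pi_s(\overline{Kx'}).$$
Given $\mathbf Z'$ for $x'$, put $\mathbf Z=\mathbf Z'\times_{\mathcal B_s}\mathcal B$. The required property follows from flat base change, (5.3), Lemma 5.1 and the degree computation in §5.1.

**Step 2: $\mathbf V_k$ is a normal variety.** On the special fibre, the higher direct images of $\mathcal O$ vanish. The long exact sequence for multiplication by $p$ and Nakayama's lemma then give $R^if_*\mathcal O_{\mathbf Z}=0$ for $i>0$. So the special fibre of $\mathbf Y=\operatorname{Spec}f_*\mathcal O_{\mathbf Z}$ is the normal variety $Y$ of Step 1.

The scheme $\mathbf Y$ is normal, and it is finite over $\mathbf V$ of degree a power of $2$. Dividing the trace by the degree splits $\mathcal O_{\mathbf V}\to\mathcal O_{\mathbf Y}$. The splitting persists modulo $p$. A subring of a normal domain that is a direct summand as a module is itself a normal domain. So $\mathbf V_k$ is integral and normal.

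**Step 3: $\mathbf V_k\to\overline{K_kx_k}$ is birational.** This map is finite and surjective. The action of the smooth group $\mathbf K$ lifts to $\mathbf V$. On the generic fibre, normalization is an isomorphism over the open orbit. So by properness $x$ lifts to a point $y\in\mathbf V(R)$.

The flat group $\mathbf K_x$ fixes $y$, since it does so on the generic fibre. Thus $\gamma x_k\mapsto\gamma y_k$ defines a section of $\mathbf V_k\to\overline{K_kx_k}$ over the open orbit. As $\mathbf V_k$ is integral, the map is birational. It is therefore the normalization.

**Step 4: the group $\mathbf G^\imath$.** On each geometric fibre, $G^\theta=T^\theta K$ for the standard torus $T$ [BS22, §3.3]. The stabilizer of $x$ is the product of $T_x^\theta$ and a connected unipotent group. Over $R$, each of $T^\theta$ and $T_x^\theta$ is a product of a split torus and copies of $\mu_2$.

So every component of a geometric fibre of $\mathbf G^\theta$, or of the stabilizer, is met by an $R$-point of that group scheme. Since $\mathbf K$ is open and closed in $\mathbf G^\theta$, there are $\gamma_1,\dots,\gamma_r\in\mathbf G^\theta(R)$ such that $G^\theta x=\bigsqcup_i\gamma_iKx$ on both geometric fibres. The normalization for $\mathbf G^\imath$ is then the disjoint union of the translates $\gamma_i\mathbf V$, and its fibres are as claimed.

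Finally, for either group, suppose the orbit closure over $k$ is normal. Then the map from $\mathcal O_{\mathcal B_R}$ to the structure sheaf of the normalization is surjective modulo $p$, hence surjective by Nakayama's lemma. So $\mathcal Z_R$ is normal, which gives the last assertion. ∎
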